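\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\bo}{\mathbf}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\II}{\mathcal I}

\begin{document}

\title{A breakdown criterion along curves for Einstein vacuum equations in the case of asymptotically flat spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the maximal foliation of an asymptotically flat vacuum spacetime continues beyond a time $t_*$ as soon as $n|k|$ is integrable in time along each Lipschitz curve. Here $n$ is the lapse and $k$ the second fundamental form. The criteria of Klainerman--Rodnianski, Parlongue and Wang involve the sup norms over the leaves of both $k$ and $\nabla\log n$. We assume nothing on the lapse or its gradient, and no uniformity with respect to the curve. In particular the condition $\int_0^{t_*}\|k\|_{L^\infty}dt<\infty$ is sufficient by itself.
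\end{abstract}

\tableofcontents

\section{Breakdown of maximal foliations :}

\subsection{Introduction :}

Let $\mathcal M=[0,t_*)\times\Sigma$, with $t_*<\infty$, carry a smooth solution $\bo g=-n^2dt^2+g$ of the Einstein vacuum equations in dimension $3+1$. We write $\bo T=n^{-1}\pa_t$ for the unit normal to the leaves $\Sigma_t$, and $\bo D$, $\nabla$ for the connections of $\bo g$, $g$. The second fundamental form is $k(X,Y)=-\bo g(\bo D_X\bo T,Y)$. The curves $t\mapsto(t,x)$ are called normal lines. The leaves are assumed maximal, so the equations read
\begin{gather}
\operatorname{tr}k=0,\qquad \nabla^jk_{ij}=0,\qquad R=|k|^2,\label{con}\\
\pa_tg_{ij}=-2nk_{ij},\qquad \pa_tk_{ij}=-\nabla_i\nabla_jn+n(R_{ij}-2k_{ia}k^a_j),\label{evo}\\
\Delta n=|k|^2n.\label{lapse}
\end{gather}

We work in the class of the local existence theorem of \cite{ck}, as \cite{pa} does. Thus $\Sigma$ is diffeomorphic to $\mathbb R^3$, and near infinity the initial data satisfy
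\[
g_{ij}=(1+m_0/r)\delta_{ij}+o_4(r^{-3/2}),\qquad k_{ij}=o_3(r^{-5/2}).
\]
On compact subintervals of $[0,t_*)$, the metric $g(t)$ is uniformly equivalent to $g(0)$ and $(k,Ric)$ is continuous in $H_{3,1}\times H_{2,1}$. Here $\|h\|_{H_{l,1}}^2=\sum_{i\le l}\int(1+d_0^2)^{1+i}|\nabla^ih|^2$, with $d_0$ the distance to a base point. Finally $n\to1$ at infinity on each leaf, so that $0<n\le1$ by the maximum principle. We call such an $\mathcal M$ a \emph{regular development}. We ask when it can be extended, together with its foliation, beyond $t_*$.

For constant mean curvature (CMC) foliations, Anderson \cite{an} showed that a pointwise bound on the spacetime curvature $\bo R$ suffices. Klainerman and Rodnianski \cite{kr} replaced it by pointwise bounds on $k$ and $\nabla\log n$. Parlongue wrote out the asymptotically flat case and weakened these bounds as follows.

\begin{thm}[\cite{pa}]\label{old}
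A regular development extends beyond $t_*$ if
\[
\sup_{\mathcal M}n^{-1}<\infty\quad\text{and}\quad\int_0^{t_*}\big(\|k\|_{L^\infty(\Sigma_t)}+\|\nabla\log n\|_{L^\infty(\Sigma_t)}\big)^2dt<\infty .
\]
\end{thm}

Wang \cite{wa} lowered the exponent $2$ to the scale invariant value $1$ for CMC foliations, and noted that her method also applies to maximal ones. For maximal foliations that criterion can also be deduced from the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{krs}. See \cite{sh} for matter fields, and \cite{pa2} for a local version in time-harmonic gauge. All these integral criteria involve the whole deformation tensor of $\bo T$, that is both $k$ and $\nabla\log n$. Our result is the following.

\begin{thm}{\bf[Main theorem]}\label{main}
Let $\mathcal M$ be a regular development. Suppose that
\begin{equation}\label{hyp}
\int_0^{t_*}(n|k|)(t,x(t))\,dt<\infty
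\end{equation}
for every Lipschitz curve $x:[0,t_*]\to(\Sigma,g(0))$. Then the spacetime and its maximal foliation extend beyond $t_*$.
\end{thm}

\begin{thm}{\bf[Breakdown criterion]}\label{crit}
If the foliation breaks down at a finite time $t_*$, there is one Lipschitz curve along which $\int_0^{t_*}n|k|\,dt=\infty$. In particular $\int_0^{t_*}\|k\|_{L^\infty(\Sigma_t)}dt=\infty$.
\end{thm}

The main step concerns one point at a time. Let $\bo M\supset\mathcal M$ be the maximal globally hyperbolic development of the initial data \cite{cg}.

\begin{thm}\label{local}
Let $x_0\in\Sigma$. If \eqref{hyp} holds for the Lipschitz curves with $x(t_*)=x_0$, then the normal line through $x_0$ has a future endpoint in $\bo M$.
\end{thm}

\subsection{Remarks on the theorems :}

The introduction of \cite{kr} suggests that $\nabla\log n$ might be removed from the criterion in exchange for a pointwise bound on $n$. The question is taken up in \cite[\S1.2]{pa}, which points out a circularity. Elliptic estimates for $\nabla n$ need a curvature bound, while the energy estimate for the curvature needs $\nabla n$. Theorem \ref{crit} answers the question, and shows that the bound on $n$ is not needed either.

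Condition \eqref{hyp} is scale invariant and is much weaker than $k\in L^1_tL^\infty_x$. As a condition on a function it implies no bound in any space $L^q_tL^p_x$. For example, take $|x_j|=1/j$, and let a function equal $j!$ on $[t_*-2^{-j},t_*-2^{-j-1})\times B_{1/(2j)}(x_j)$ and vanish elsewhere. Each Lipschitz curve meets only finitely many of these sets.

The curve in Theorem \ref{crit} has bounded speed, but it may be faster than light. We do not know whether it can be taken causal. We also treat only maximal foliations, because Theorem \ref{KRS} below is stated for maximal data.

Let us describe the proof. By a selection argument, the integrals \eqref{hyp} are uniformly small in a wide backward cone with vertex $(t_*,x_0)$. We then work one derivative below the curvature, with the $L^2$ means of $\pa g$ and $k$ on small balls. At scale $r$, the metric is a harmonic function plus a wave. Equipartition of energy bounds the wave by the integrals of $n|k|$ taken a proper time of order $r$ earlier. Different scales use essentially disjoint time intervals, so the contributions can be summed. The result is a Dini condition on $g$, proved without any curvature bound, and this breaks the circularity.

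The Dini condition controls $\int|\nabla n|dt$ along causal curves. Hence the Bel--Robinson energy near $x_0$ grows more slowly than the self-similar rate, and the bounded $L^2$ curvature theorem gives Theorem \ref{local}. Bartnik's gradient estimate \cite{ba} then shows that the leaves cannot degenerate inside $\bo M$.

Throughout, $\les$ and $C$ stand for universal constants unless we say otherwise, and $B_r(x)$ is a coordinate ball. We use the following standard facts about $\bo M$. Each $\Sigma_t$ is a Cauchy hypersurface whose maximal development is $\bo M$. The domain of dependence of an open subset of $\Sigma_t$ is the maximal development of the data on that subset. Since $n\le1$, a causal curve from $\Sigma_t$ to $\Sigma_{t'}$ has length at most $t'-t$. Note also that the volume form $d\mu$ of $g$ does not depend on $t$.

\subsection{Control of the lapse in a cylinder :}

Let $I=[t_0,t_1]$. Consider a smooth solution of \eqref{con}--\eqref{lapse} on $I\times\bar B_{16}$, with $0<n\le1$ and no boundary condition. We make two assumptions.
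\begin{itemize}
\item[\bf(H1)] $|g-\delta|+|\pa g|+|k|\le\e$ at $t=t_0$.
\item[\bf(H2)] $\int_I(n|k|)(t,x(t))dt\le\e$ for every Lipschitz $x:I\to\bar B_{16}$ with $|\dot x|\le L$.
\end{itemize}
Here $\pa$ denotes spatial derivatives and $|\dot x|$ is Euclidean. Applying (H2) to constant curves gives $|g-\delta|\les\e$ on the whole cylinder. To \emph{rescale by $\lambda$} is to replace $(g,k,n)$ by $(g,\lambda k,n)(\lambda t,\lambda x)$.

\begin{thm}\label{cyl}
There are universal constants $L\ge5$ and $\eta_0>0$ with the following property. Let $0<\eta\le\eta_0$ and $\e=\eta^8$, and assume (H1) and (H2). Then, whatever the length of $I$:
\begin{itemize}
\item[i)] If $I'\subset I$ is a closed interval and $x:I'\to B_3$ is Lipschitz with $|\dot x|\le2n$, then
\[
\int_{I'}|\nabla n|(t,x(t))\,dt\les\e+|I'|.
\]
\item[ii)] At each $t\in I$ we have $\|fk\|_{L^2}\les\eta\|\pa f\|_{L^2}$ for $f\in C_c^\infty(B_7)$. Moreover there are $g(t)$-harmonic functions $u=(u^1,u^2,u^3)$ on $B_6$ with $u(0)=0$ and $|\pa u-\mathrm{Id}|\les\eta$.
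\end{itemize}
\end{thm}

Section 2 is devoted to the proof. We first deduce the other theorems.

\subsection{Reduction to a cone and energy estimates :}

Let $x_0$ be as in Theorem \ref{local}. By \eqref{hyp} for the constant curve, $g(t,x_0)$ has a positive definite limit as $t\to t_*$. Choose a chart centered at $x_0$ in which this limit is $\delta$. Let $\eta$ be a small universal constant, and put
\[
\e=\eta^8,\qquad M=200,\qquad c=\eta^{-1}\ge\max(L,16M).
\]

\begin{lem}\label{select}
There are $t_0<t_*$ and $\tau_1>0$ with the following property. For $0<\tau\le\tau_1$ and $0<R\le c\tau$, the cylinder $[t_0,t_*-\tau]\times\bar B_R$, rescaled by $R/16$, satisfies (H1) and (H2).
\end{lem}

\begin{proof}
We claim that, for $t_0$ near $t_*$, every arc of speed at most $c$ in the cone $\{|x|\le c(t_*-t),\ t_0\le t<t_*\}$ has $\int n|k|dt\le\e$. Otherwise there are such arcs with integral larger than $\e$, defined on intervals $[a_j,b_j]$ with $t_*-a_{j+1}\le\frac12(t_*-b_j)$. Join consecutive arcs by straight segments; these have speed at most $3c$. We obtain a Lipschitz curve which ends at $x_0$ and violates \eqref{hyp}. This proves the claim, and with it (H2).

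We may also assume $|g(t_0,0)-\delta|\le\e/2$. Since the solution is smooth at time $t_0$, (H1) holds after rescaling if $\tau_1$ is small.
\end{proof}

Let $E$ and $H$ be the electric and magnetic parts of $\bo R$, and let $\mathcal W=|E|^2+|H|^2$.

\begin{prop}\label{BR}
There is a constant $C_*$, depending on the solution, such that for $\tau=2^{-j}\tau_1$, $j\ge0$,
\[
\int_{B_{M\tau}}\mathcal W(t_*-\tau)\,d\mu\le C_*\tau^{-1/2}.
\]
\end{prop}

\begin{proof}
The divergence identity and the positivity of the Bel--Robinson tensor \cite{ck} give
\[
\pa_t\mathcal W+\operatorname{div}(n\mathcal P)=O\big((n|k|+|\nabla n|)\mathcal W\big),\qquad|\mathcal P|_g\le\mathcal W.
\]
The smooth field $Y=n\mathcal P/(1+\mathcal W)$ satisfies $|Y|_g\le n$. Along its flow, the density $(1+\mathcal W)d\mu$ grows at most by the factor $\exp\big(C\int(n|k|+|\nabla n|)dt\big)$.

In the cone $\{|x|\le M(t_*-t),\ t\ge t_*-\tau_1\}$ the metric is close to $\delta$. So the flow lines satisfy $|\dot x|\le2n\le2$ there, and they stay in this cone when followed backwards. Consider one of them on $[t_*-2\tau,t_*-\tau]$. Rescale the cylinder of Lemma \ref{select} with $R=c\tau$. The flow line then lies in $\bar B_2$, and the interval has length $16\eta$. By (H2) and Theorem \ref{cyl} i), the scale invariant integral $\int(n|k|+|\nabla n|)dt$ over this interval is $O(\eta)$. For small $\eta$, each dyadic interval therefore contributes a factor at most $\sqrt2$.
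\end{proof}

\subsection{Endpoints of the normal lines :}

We use the following form of the bounded $L^2$ curvature theorem.

\begin{thm}[\cite{krs,cz1,cz2}]\label{KRS}
There is $\e_0>0$ with the following property. Let $(g,k)$ be a smooth solution of \eqref{con} on $\bar B_1$ with $\|g-\delta\|_{H^2}+\|k\|_{H^1}\le\e_0$. Then it extends to smooth asymptotically flat maximal data on $\mathbb R^3$ whose maximal development $\tilde{\bo M}$ contains a slab $[0,1]\times\mathbb R^3$ with metric $-\tilde n^2d\tilde t^2+\tilde g$ and $\tilde n\ge1/2$.
\end{thm}

The extension is constructed in \cite{cz1}, and the slab comes from the small data theorem of \cite{krs}. The two are combined in \cite[\S3]{cz2}. The bound $|\tilde n-1|\les\e_0$ belongs to the estimates of \cite{krs,sz}.

\begin{proof}[Proof of Theorem \ref{local}]
Take $\tau=2^{-j}\tau_1$ with $j$ large, and rescale by $M\tau/16$. We work on the leaf $t=t_*-\tau$. By Proposition \ref{BR}, the rescaled curvature satisfies $\int_{B_{16}}\mathcal W\les C_*\tau^{1/2}$. So we may assume $\|E\|_{L^2}+\|H\|_{L^2}\le\eta$ on $B_{16}$. Apply Theorem \ref{cyl} ii) to the cylinder with $R=M\tau$, and use $u$ as coordinates. Their range contains $B_5$, and there $|g-\delta|\les\eta$ and $\|k\|_{L^2}\les\eta$. In these harmonic coordinates the Gauss and Codazzi equations give
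\begin{gather*}
g^{ab}\pa_a\pa_bg_{ij}=O(|E|+|k|^2+|\pa g|^2),\\
\pa_ik_{jl}-\pa_jk_{il}=O(|H|+|\pa g||k|),\qquad \pa_ik_{il}=O(\eta|\pa k|+|\pa g||k|).
\end{gather*}
Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$, and put
\[
X=\|\chi^2\pa^2g\|_{L^2}+\|\chi^2\pa k\|_{L^2},\qquad Y=\|\chi\pa g\|_{L^4},\qquad Z=\|\chi k\|_{L^4}.
\]
Integrating by parts against $g-\delta$ gives $Y^4\les\eta(Y^2X+Y^3)$. Theorem \ref{cyl} ii) with $f=\chi^2k_{ij}$ gives $Z^2\les\eta(X+\eta)$. Thus $Y^2+Z^2\les\eta(X+\eta)$. The flat $L^2$ estimates for the Laplacian and for the div--curl system give
\[
X\les\eta+\eta X+Y+Y^2+Z^2 .
\]
Hence $X+Y\les\eta$. For small $\eta$, Theorem \ref{KRS} applies to the ball $\mathcal B=\{|u|<1\}$. We identify the domains of dependence $D(\mathcal B)$ in $\bo M$ and in $\tilde{\bo M}$.

Let $\ell$ be the part of the normal line through $x_0$ to the future of our leaf, and let $q\in\ell$. After rescaling, the remaining time is $16/M$. A past causal curve from $q$ has coordinate speed at most $2$. It therefore meets the leaf in $\{|u|\le1/4\}$, and its length is at most $16/M<1/8$. In particular $\ell\subset D(\mathcal B)$.

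Now view $\ell$ in $\tilde{\bo M}$. If $q=(\tilde t,z)$ lies in the slab, apply the last remark to the segment from $(0,z)$ to $q$. It gives $|z|\le1/4$ and $\tilde t\le1/4$. So $\ell$ stays in a compact set, and has a future endpoint $p\in\tilde{\bo M}$. The trace of $I^-(p)=\bigcup_{q\in\ell}I^-(q)$ on $\{\tilde t=0\}$ lies in $\{|u|\le1/4\}$. The same holds for its closure, which is the trace of $J^-(p)$. Hence $p\in D(\mathcal B)\subset\bo M$.
\end{proof}

\subsection{Geometric control of the leaves :}

The next lemma is a version of Bartnik's interior gradient estimate \cite{ba}. We include his argument in the form we need. Let $X$ be a future unit timelike field on an open subset of $\bo M$. We measure tensors with the Riemannian metric $\bo g+2X^\flat\otimes X^\flat$, and put $\Theta=-\bo g(\bo T,X)\ge1$.

\begin{lem}\label{tilt}
Let $f$ be continuous on this open set, with $\mathcal L=\{f\ge0\}\cap J^+(\Sigma_0)$ compact. Suppose that at each point of $\mathcal L$, $f$ is touched from below by a $C^2$ function $\tilde f$ with
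\[
\bo g(\bo D\tilde f,\bo D\tilde f)\le-\tfrac12,\qquad f+|\bo D\tilde f|+|\bo D^2\tilde f|+|\bo DX|+|\bo D^2X|\le K
\]
at that point. Then $\Theta f^m\le C$ on $\mathcal L\cap\mathcal M$, where $m$ and $C$ depend only on $K$.
\end{lem}

\begin{proof}
Constants in this proof depend on $K$. An orthonormal frame $e_i$ of a leaf has $|e_i|\le C\Theta$. By \eqref{con},
\begin{align*}
\nabla_i\Theta&=k_{ij}\bo g(e_j,X)-\bo g(\bo T,\bo D_iX),\\
\Delta\Theta&=|k|^2\Theta+2k_{ij}\bo g(e_j,\bo D_iX)-\bo g(\bo T,\bo D^2_{ii}X).
\end{align*}
Since $k$ is traceless, the squares of its eigenvalues are at most $\frac23|k|^2$. So $|\nabla\log\Theta|^2\le\frac34|k|^2+C\Theta^2$, and
\[
\Delta\log\Theta\ge\tfrac{15}{16}|k|^2-|\nabla\log\Theta|^2-C\Theta^2\ge\tfrac14|\nabla\log\Theta|^2-C\Theta^2 .
\]
We also have $|\nabla\tilde f|^2\ge C^{-1}\Theta^2-C$, and $|\Delta\tilde f|\le C\Theta^2$ by maximality. A positive maximum of $\Theta f^m$ on the compact set $\Sigma_t\cap\mathcal L$ is a local maximum of $\log\Theta+m\log\tilde f$. At such a point we get
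\[
(m^2/4-m)|\nabla\tilde f|^2\le Cm\Theta^2 .
\]
For large $m$ this forces $\Theta\le C$ at that point, which proves the lemma.
\end{proof}

Where $\Theta$ is bounded, the leaves are uniformly spacelike graphs in local coordinates, and the maximal surface equation is uniformly elliptic. The interior $C^{1,\kappa}$ and Schauder estimates \cite{gt} then bound $k$, given a $C^2$ bound on the coefficients of $\bo g$. The components of $\bo R$ in a frame adapted to $\bo T$ are bounded as well.

\begin{prop}\label{bounded}
If every normal line has a future endpoint in $\bo M$, then $|k|$ and $\mathcal W$ are bounded on $\mathcal M$.
\end{prop}

\begin{proof}
{\it Near a given normal line.} Let $p$ be the endpoint of the normal line through $x$, and take $p'\in I^+(p)$. Set $f=d(\cdot,p')-\frac12d(p,p')$, where $d$ is the Lorentzian distance. By global hyperbolicity $f$ is continuous and $\mathcal L$ is compact. So is the set of unit initial velocities of the maximizing geodesics from $\mathcal L$ to $p'$, since these have length at least $\frac12d(p,p')$. For $q\in\mathcal L$, let $q'$ lie on such a geodesic at a fixed small distance from $q$. Then
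\[
\tilde f=d(\cdot,q')+d(q',p')-\tfrac12d(p,p')
\]
touches $f$ from below at $q$, with uniform bounds. This is Calabi's device; see \cite{agh}.

By Lemma \ref{tilt} and the remark after it, $\Theta$, $|k|$ and $\mathcal W$ are bounded on $\mathcal M\cap\mathcal N$ for some neighborhood $\mathcal N$ of $p$. The field $\pa_t=n\bo T$ is bounded there. Hence $[t',t_*)\times U\subset\mathcal N$ for some $t'<t_*$ and some neighborhood $U$ of $x$.

{\it Near infinity.} As $x\to\infty$, the initial data on $B_{100t_*}(x)$ tend to the trivial data in $H^4\times H^3$. By the classical local theory \cite{hkm}, their development contains the region $\{0\le y^0\le20t_*,\ |y|\le30t_*\}$ in wave coordinates centered at $x$. In this region $\bo g$ is $C^2$-close to the Minkowski metric. Apply Lemma \ref{tilt} with $X$ proportional to $\pa_{y^0}$ and
\[
f=10t_*-y^0-\tfrac12(t_*^2+|y|^2)^{1/2}.
\]
Points of $\mathcal M$ lie within Lorentzian distance $t_*$ of $\Sigma_0$. So on the normal line through $x$ we have $y^0\le2t_*$ and $|y|\le4t_*$, whence $f\ge5t_*$. This gives bounds along that line which do not depend on $x$. A finite covering of the remaining compact set ends the proof.
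\end{proof}

\subsection{Conclusion :}

Assume \eqref{hyp} for all Lipschitz curves. By Theorem \ref{local}, Proposition \ref{bounded} and the Gauss equation $Ric=E+k\cdot k$, both $k$ and $Ric$ are bounded on $\mathcal M$. The metrics $g(t)$ are then uniformly equivalent to $g(0)$, and their harmonic radii are bounded below. Harnack's inequality and the gradient estimate for \eqref{lapse} show that $\nabla\log n$ is bounded. By Gronwall's inequality, so is $\int_{\Sigma_t}\mathcal W$.

It remains to bound $n$ from below. By \eqref{con} and \eqref{evo},
\[
\frac d{dt}\int_{\Sigma_t}|k|^2=2\int_{\Sigma_t}nk^{ij}(E_{ij}+k_{ia}k^a_j),
\]
so $\|k\|_{L^2(\Sigma_t)}$ is bounded. Test \eqref{lapse} with the compactly supported function $(\frac34-n)_+$ and use the Sobolev inequality. This bounds the volume of $\{n\le\frac12\}$ uniformly in $t$. Every point of a leaf is therefore within a fixed distance of a point where $n>\frac12$. The bound on $\nabla\log n$ now gives $\inf_{\mathcal M}n>0$.

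Thus $n^{-1}$, $k$, $\nabla\log n$ and $\bo R$ are all bounded. Theorem \ref{old}, in the bounded case that goes back to \cite{kr}, gives the extension. This proves Theorem \ref{main}. Theorem \ref{crit} follows since $n\le1$.

\section{The lapse and the metric in a cylinder :}

In this section we prove Theorem \ref{cyl}. No constant denoted by $C$ or $\les$ depends on $L$, $\eta$ or $I$.

\subsection{Structure equations :}

Let $V^i=g^{ab}\Gamma^i_{ab}$, regarded as a vector field on the chart. Then $V_j=g^{ab}\pa_ag_{bj}-\frac12\pa_j\log\det g$. Since $\det g$ does not depend on $t$, (H1) gives
\begin{equation}\label{divg}
|\pa_ig_{ij}|\les|V|+\e+\e|\pa g|.
\end{equation}
We also have
\begin{align}
R_{ij}&=-\tfrac12g^{ab}\pa_a\pa_bg_{ij}+\nabla_{(i}V_{j)}+O(|\pa g|^2),\label{ric}\\
\pa_tV^i&=2nk^{ab}\Gamma^i_{ab}-2k^{ia}\pa_an.\label{V}
\end{align}
The derivatives of $k$ drop out of \eqref{V} because of \eqref{con}. This use of the momentum constraint is familiar from the BSSN formulation \cite{sn,bs}. Put
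\[
e=|k|^2+\tfrac14g^{ab}g^{ij}g^{lm}\pa_ag_{il}\pa_bg_{jm},\qquad P^a=ng^{ab}k^{ij}\pa_bg_{ij}-2nk^{aj}V_j .
\]
Then $e$ is comparable to $|k|^2+|\pa g|^2$, and $|P|\les ne$.

\begin{lem}
We have
\begin{equation}\label{en}
\pa_te+\nabla_aP^a=O\big(|k|\,(ne+n^{-1}|\pa n|^2+|\nabla^2n|)\big).
\end{equation}
\end{lem}

\begin{proof}
By \eqref{evo}, $\pa_t|k|^2=2k^{ij}(nR_{ij}-\nabla_i\nabla_jn)$. The second term of $e$ has time derivative $-g^{ab}\pa_a(nk^{ij})\pa_bg_{ij}+O(n|k|e)$. Insert \eqref{ric}, and use $nk^{ij}\nabla_iV_j=\nabla_i(nk^{ij}V_j)-k^{ij}\pa_in\,V_j$.
\end{proof}

Given a point $p=(t_p,x)$ of the cylinder, we use the proper time along its normal line and the corresponding lapse:
\[
s=\int_{t_p}^tn(t',x)\,dt',\qquad\nu(t,y)=\frac{n(t,y)}{n(t,x)}.
\]
All the equations hold with $(s,\nu)$ in place of $(t,n)$. This is why no lower bound on $n$ will be needed.

\subsection{Definitions :}

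Let $\phi(t,x)$ be the supremum of $\int_{t_0}^tn|k|$ over the curves in $\bar B_{16}$ of speed at most $L$ which end at $(t,x)$. By (H2), $0\le\phi\le\e$. Translating a curve and projecting it onto $\bar B_{16}$ shows that $\phi$ is Lipschitz in $x$. It follows that $\phi$ is also Lipschitz in $t$. By concatenation, $\phi$ increases by at least $\int n|k|dt$ along any arc of speed at most $L$. Hence
\begin{equation}\label{HJ}
\pa_t\phi\ge L|\pa\phi|+n|k|\quad\text{almost everywhere}.
\end{equation}

For $p=(t_p,x)$ let $I(p,r)=\{t\in I:|s|\le r\}$. Define the scale invariant quantity
\[
A(p,r)^2=\frac1r\sup_{I(p,r)}\int_{B_r(x)}e\,dy+\frac1r\int_{I(p,r)}\int_{B_r(x)}n|k|\,e\,dy\,dt .
\]
Note that $rA(p,r)^2$ is nondecreasing in $r$. We also set
\[
A^*(p,r)=r\int_r^1A(p,r')\frac{dr'}{r'^2},\qquad\alpha=r+A^*,\qquad\beta=r+\eta A^* .
\]
A radius is called \emph{small} if it is below a universal constant, which may decrease from one statement to the next. For small $r$ we have $A\les A^*$. Replacing $r$ by a comparable radius changes $\alpha$ and $\beta$ by bounded factors.

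\subsection{Bootstrap assumption and consequences :}

The bootstrap assumption is
\begin{equation}\tag{BA}
\int_0^1A(p,r)\frac{dr}r\le\eta\qquad\text{for all }p\in I\times B_8 .
\end{equation}

\begin{prop}\label{boot}
If $L$ is large and $\eta$ is small, then (H1), (H2) and (BA) imply conclusions i) and ii) of Theorem \ref{cyl}. They also imply
\begin{equation}\label{improve}
\int_0^2A(p,r)\frac{dr}r\les\eta^{3/2}\qquad\text{for }p\in I\times\{0\}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{cyl}, given Proposition \ref{boot}]
Let $\varrho(x)=(16-|x|)/8$. For $t'\in I$, compute $A$ with $[t_0,t']$ in place of $I$, and put
\[
\mathcal D(t')=\sup_{p\in[t_0,t']\times B_{16}}\int_0^{\varrho(x)}A(p,r)\frac{dr}r .
\]
The solution is smooth on a compact cylinder, so $A/r$ is bounded and $\mathcal D$ is continuous. Also $\mathcal D(t_0)\les\e$.

Suppose $\mathcal D(t')\le\eta$ and fix $x\in B_{16}$. Move $x$ to the origin and rescale by $\lambda=\varrho(x)/2\le1$. This preserves (H1) and (H2). Since $\varrho\ge\lambda$ on $B_{8\lambda}(x)$, (BA) holds for the rescaled solution. Then \eqref{improve} gives $\mathcal D(t')\le C\eta^{3/2}\le\eta/2$. By continuity $\mathcal D(t_1)\le\eta$. So (BA) holds for the original solution, and i) and ii) follow.
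\end{proof}

From now on we assume (BA). For $p\in I\times B_8$ and $r\le1$ it gives
\begin{equation}\label{sums}
\sum_{j\ge1}A(p,2^{-j}r)\les\eta,\qquad A^*(p,r)\le\eta,\qquad\int_0^1A^*(p,r)\frac{dr}r\le\eta .
\end{equation}
The next three lemmas hold at each fixed time. Let $W=e^{1/2}1_{B_7}$, and let $\II f=|\cdot|^{-2}*f$.

\begin{lem}\label{pot}
We have $|\cdot|^{-1}*W^2\les\eta^2$. For $2\le q\le\infty$, with $q'$ the dual exponent,
\[
\|\II(Wf)\|_{L^q}\les\eta\|f\|_{L^q},\qquad\|W\II f\|_{L^{q'}}\les\eta\|f\|_{L^{q'}} .
\]
\end{lem}

\begin{proof}
A covering gives $\|W\|_{L^2}\les\eta$. Decomposing into dyadic annuli and using \eqref{sums}, we get the first bound, and also $\II W\les\eta$. The latter is the case $q=\infty$. For $q=2$,
\[
\|\II(Wf)\|_{L^2}^2=C\iint\frac{(Wf)(y)(Wf)(z)}{|y-z|}\les\iint\frac{f(y)^2W(z)^2}{|y-z|}\les\eta^2\|f\|_{L^2}^2 .
\]
Interpolation and duality give the rest.
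\end{proof}

Write $[F]_{y,r}^2=r^{-3}\int_{B_r(y)}|F|^2$. The following is the usual Campanato argument for Dini coefficients; compare \cite{dm,dk}.

\begin{lem}\label{harm}
Let $u$ be $g$-harmonic near $\bar B_r(y)\subset B_8$, with $r\le1$. For every constant covector $\xi$,
\begin{equation}\label{camp}
|\pa u(y)-\xi|\les[\pa u-\xi]_{y,r}+\eta\sup_{B_r(y)}|\pa u| .
\end{equation}
Moreover $|\pa u(y)|\les r^{-1}\sup_{B_r(y)}|u|$.
\end{lem}

\begin{proof}
Let $m=\sup_{B_r(y)}|\pa u|$ and $p=(t,y)$. On $B_{r'}(y)$, $r'\le r$, replace the coefficients $\sqrt{\det g}\,g^{ab}$ by their means. Let $u'$ solve the resulting equation with the boundary values of $u$. By Poincar\'e's inequality, $[\pa(u-u')]_{y,r'}\les mA(p,r')$. By interior estimates for $u'$, the excess $X(r')=\inf_\xi[\pa u-\xi]_{y,r'}$ satisfies
\[
X(\theta r')\le C\theta X(r')+C_\theta\,mA(p,r').
\]
Fix a small dyadic $\theta$, and sum over $r'=\theta^jr/2$ using \eqref{sums}. The sum of the excesses bounds the variation of the means of $\pa u$, which gives \eqref{camp}.

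Next let $m'=\sup_{z\in B_{r/2}(y)}(r/2-|z-y|)^{3/2}|\pa u(z)|$. Apply \eqref{camp} at $z$, with $\xi=0$ and radius $\frac12(r/2-|z-y|)$. This gives $m'\les\|\pa u\|_{L^2(B_{r/2}(y))}+\eta m'$. We absorb the last term and use Caccioppoli's inequality.
\end{proof}

Conclusion ii) of Theorem \ref{cyl} follows. Its first part comes from $|f|\les\II|\pa f|$ and Lemma \ref{pot}. For the second, let $u^i$ be harmonic in $B_7$ with boundary values $y^i$. Since $|g-\delta|\les\e$, we have $\|\pa u-\mathrm{Id}\|_{L^2}\les\e$. Lemma \ref{harm} first bounds $\pa u$ on $B_{13/2}$, and then gives $|\pa u-\mathrm{Id}|\les\eta$ on $B_6$. Finally subtract $u(0)$.

\begin{lem}\label{lap}
There is a universal $\kappa\in(0,1)$ such that for $y,z\in\bar B_6$
\begin{equation}\label{harnack}
n(y)\les n(z),\qquad|n(y)/n(z)-1|\les\eta^2+|y-z|^\kappa .
\end{equation}
On $B_5$ we have
\begin{equation}\label{riesz}
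|\pa\log n|\les1+\II(|k|^21_{B_6}).
\end{equation}
\end{lem}

\begin{proof}
The Dirichlet Green functions of $g$ on balls satisfy $G(y,z)\les|y-z|^{-1}$ \cite{lsw}. Let $\Delta u=|k|^2u$ in $B_7$, with $u=1$ on the boundary. Then $0<u\le1$, and $1-u\les\eta^2$ by Lemma \ref{pot}. The positive function $n/u$ solves $\operatorname{div}(u^2\nabla(n/u))=0$. Moser's Harnack inequality and the H\"older estimate \cite{gt} give \eqref{harnack}. (This is the Harnack inequality for potentials of Kato class, cf.\ \cite{cfg}.)

On $B_6$ write $n=h-\int G(\cdot,z)|k|^2n\,d\mu(z)$, where $h$ is harmonic with the boundary values of $n$. For $y\in B_5$, Lemma \ref{harm} gives $|\pa h(y)|\les n(y)$ and $|\pa_yG(y,z)|\les|y-z|^{-2}$. This proves \eqref{riesz}.
\end{proof}

\subsection{Error terms :}

Fix $p=(t_p,x)\in I\times B_3$ and a small $r$. In this subsection and in \ref{closure}, balls are centered at $x$, and $\alpha,\beta$ are evaluated at $(p,r)$ unless we say otherwise. By \eqref{harnack}, $\nu$ is comparable to $1$. Note that $\eta\alpha\le\beta\le\alpha\les1$.

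\begin{lem}\label{fixed}
At each time in $I(p,r)$,
\begin{align}
\|\pa\nu\|_{L^2(B_{2r})}&\les r^{1/2}\beta,\label{n1}\\
\int_{B_r}|k||\pa\nu|^2&\les\int_{B_{4r}}|k|^3+r^{-2}\beta^2\int_{B_r}|k|,\label{n2}\\
\int_{B_r}|k||\nabla^2\nu|&\les\int_{B_{4r}}|k|^3+r^{-1/2}\beta\|k\|_{L^2(B_r)}.\label{n3}
\end{align}
\end{lem}

\begin{proof}
Let $r\le r'\le1$. The integral $\int_{B_{r'}}|k|^2$ is at most $r'A(p,r')^2$, and it is $O(\eta^2r')$ by Lemma \ref{pot}. So it is $O(\eta r'A(p,r'))$. Hence \eqref{riesz} gives
\[
|\pa\nu|\les F+\beta/r\quad\text{on }B_{2r},\qquad F=\II(|k|^21_{B_{4r}}).
\]
By Lemma \ref{pot}, $\|F\|_{L^q}\les\eta\|k\|_{L^q(B_{4r})}$ for $q=2,3$. This proves \eqref{n1} and \eqref{n2}.

Let $\bar\nu$ be the mean of $\nu$ on $B_{2r}$. Put $u=\chi(\nu-\bar\nu)$, with $\chi$ a cutoff in $B_{2r}$ equal to $1$ on $B_r$. Since $g^{ab}\pa_a\pa_b\nu=|k|^2\nu+V^a\pa_a\nu$,
\[
|g^{ab}\pa_a\pa_bu|+W|\pa\nu|\les\big(|k|^2+WF\big)+\big(r^{-1}\beta W+r^{-1}|\pa\nu|+r^{-2}|\nu-\bar\nu|\big)
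\]
on $B_{2r}$. By Lemma \ref{pot}, the first bracket has $L^{3/2}$ norm $O(\|k\|^2_{L^3(B_{4r})})$. By \eqref{n1} and Poincar\'e's inequality, the second has $L^2$ norm $O(r^{-1/2}\beta)$. As $|g-\delta|\les\e$, the map $g^{ab}\pa_a\pa_bu\mapsto\pa^2u$ is given by a Neumann series of Calder\'on--Zygmund operators, bounded on both spaces. Finally $|\nabla^2\nu|\les|\pa^2u|+W|\pa\nu|$ on $B_r$, and H\"older's inequality gives \eqref{n3}.
\end{proof}

The next lemma takes the place of a bound for $k$ in $L^1_tL^\infty_x$.

\begin{lem}\label{cubic}
Let $J\subset I(p,r)$ be an interval, and let $\omega\le\e$ be the oscillation of $\phi$ on $J\times B_{8r}$. Write $\iint$ for $\int_J\int_{B_r}dy\,ds$. Then
\begin{gather}
\sup_{B_r}\int_J|k|\,ds\les\omega,\qquad\iint|k|(e+|\pa\nu|^2)\les\omega r\alpha^2,\qquad\iint|k|^2\les\omega r^2\alpha,\label{c1}\\
\iint|k|\big(e+|\pa\nu|^2+|\nabla^2\nu|\big)\les r\min(\alpha\beta,\e^{1/2}).\label{c2}
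\end{gather}
\end{lem}

\begin{proof}
The first bound follows from \eqref{HJ}. Together with the definition of $A$ and Lemma \ref{fixed} at radius $8r$, it gives the crude estimate
\[
\int_J\int_{B_{8r}}|k|\big(e+|\pa\nu|^2+|\nabla^2\nu|\big)dy\,ds\les r\alpha^2 .
\]
Let $\bar\phi$ be the supremum of $\phi$ on $J\times B_{8r}$. Let $\chi$ be a cutoff in $B_{8r}$ equal to $1$ on $B_{4r}$. Multiply \eqref{en} by $\chi(\bar\phi-\phi)$ and integrate by parts. The boundary terms in time, the term with $\pa\chi$ and the right side of \eqref{en} all carry the factor $\bar\phi-\phi\le\omega$. Therefore
\[
\int_J\int\chi\,(e\,\pa_t\phi+P^a\pa_a\phi)\,d\mu\,dt\les\omega r\alpha^2 .
\]
Since $n\le1$, we have $|P|\le Le$ once $L$ exceeds a universal constant. By \eqref{HJ} the bracket is then at least $n|k|e$. So
\[
\int_J\int_{B_{4r}}|k|\,e\,dy\,ds\les\omega r\alpha^2 .
\]
With \eqref{n2} this gives the second bound in \eqref{c1}. The third follows from $(\iint|k|^2)^2\le\iint|k|\cdot\iint|k|^3$. By \eqref{n3}, the left side of \eqref{c2} is at most $C\e r\alpha^2+C\beta(\iint|k|^2)^{1/2}$. Since $\iint|k|^2\les r^2\min(\alpha^2,\e)$, this gives \eqref{c2}.
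\end{proof}

\subsection{Summation along curves :}

Let $\omega(p,r)$ be the oscillation of $\phi$ on $I(p,r)\times B_{8r}(x)$. Let $\gamma=(t,x(t))$ be a curve as in Theorem \ref{cyl} i). Parametrize it by $\sigma=\int n(t,x(t))dt\in[0,\sigma_1]$, so that $|dx/d\sigma|\le2$. By \eqref{harnack}, $d\sigma$ is comparable to the element of proper time of any normal line over $B_6$.

For small $r$, let $p_j=(t_j,x_j)=\gamma(jr)$, $0\le j\le\sigma_1/r$. There is a universal $C_1\ge1$ such that the cylinders $I(p_j,C_1r)\times B_{C_1r}(x_j)$ cover the tube $\{(t,y):t\in I',\ |y-x(t)|<r\}$. Put
\[
S(r)=\sum_j\omega(p_j,C_1r)\,\alpha(p_j,C_1r).
\]

\begin{lem}\label{sum}
There is a universal $r_1>0$ such that $S(r)\les\e$ for $r\le r_1$, and $\int_0^{r_1}S(r)\,dr/r\les\e$.
\end{lem}

\begin{proof}
Let $\varphi=\phi\circ\gamma$ on $[0,\sigma_1]$, extended by $0$ to the left and by $\e$ to the right. It is nondecreasing, and $d\varphi$ is a measure of mass $\e$ on $[0,\sigma_1]$. We claim that, for a large universal $C_2$,
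\begin{equation}\label{osc}
\omega(p_j,C_1r)\le\varphi(jr+C_2r)-\varphi(jr-C_2r).
\end{equation}
Let $(t',y)\in I(p_j,C_1r)\times B_{8C_1r}(x_j)$. If $jr+C_2r\le\sigma_1$, write $\gamma(jr+C_2r)=(t'',x'')$. Since $n\le1$, we have $t''-t'\ge C_2r/2$. On the other hand $|x''-y|\le(2C_2+8C_1)r$. The segment between these two points thus has speed at most $5\le L$. Hence $\phi(t',y)\le\varphi(jr+C_2r)$. This inequality is trivial if $jr+C_2r>\sigma_1$. The lower bound is symmetric, and \eqref{osc} follows.

Let $q=\gamma(\sigma)$ with $|\sigma-jr|\le C_2r$. For $r'\ge r$, the cylinder that defines $A(p_j,r')$ lies in the one that defines $A(q,C_3r')$, with $C_3$ universal. So $A(p_j,r')\les A(q,C_3r')$ for $r\le r'\le1/C_3$. By (BA), the radii $r'\ge1/C_3$ contribute $O(r)$ to $A^*(p_j,C_1r)$. Hence $\alpha(p_j,C_1r)\les\alpha(q,r)$. The intervals in \eqref{osc} have bounded overlap, so
\[
S(r)\les\int\alpha(\gamma(\sigma),r)\,d\varphi(\sigma).
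\]
The measure $d\varphi$ does not depend on $r$. Both assertions now follow from \eqref{sums}.
\end{proof}

We can now prove conclusion i) of Theorem \ref{cyl}. By \eqref{riesz},
\[
|\nabla n|(t,x(t))\les n+\int_0^{r_1}\Big(r^{-2}\int_{B_r(x(t))}n|k|^2dy\Big)\frac{dr}r .
\]
By the third bound in \eqref{c1}, the integral of the bracket over $I'$ is $O(S(r))$. Lemma \ref{sum} then gives i).

Next take for $\gamma$ the whole normal line through $x\in B_3$, and put
\[
v(r)=r^{-1/2}\sup_{t\in I}\|V(t)\|_{L^2(B_r(x))}.
\]
By \eqref{V}, on any interval $J$ we have pointwise
\[
\Big(\int_J|\pa_sV|\,ds\Big)^2\les\int_J|k|\,ds\int_J|k|(e+|\pa\nu|^2)\,ds .
\]
Apply \eqref{c1} on each $I(p_j,C_1r)$ and sum over $j$. With (H1), this gives $v(r)\les\e r+S(r)$. Therefore
\begin{equation}\label{v}
v(r)\les\e\quad(r\le r_1),\qquad\int_0^{r_1}v(r)\frac{dr}r\les\e .
\end{equation}

\subsection{Closure of the bootstrap :}\label{closure}

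It remains to prove \eqref{improve}. Fix $p\in I\times B_3$ and a small $r$. Let $J$ be the interval $-2r\le s\le-r$. We say that $J$ is \emph{available} if $s(t_0)\le-2r$. In that case choose $\zeta\in C_c^\infty(J)$ with $\zeta\ge0$, $\int\zeta\,ds=1$ and $r|\zeta|+r^2|\zeta'|\les1$. Write $\langle f\rangle=\int\zeta f\,ds$.

\begin{lem}\label{prop}
There is a universal $\Lambda\ge2$ such that
\[
A(p,r)^2\les r^{-1}\Big\langle\int_{B_{\Lambda r}}e\Big\rangle+\min(\alpha\beta,\e^{1/2}).
\]
If $J$ is not available, this holds without the first term on the right.
\end{lem}

\begin{proof}
In the variable $s$, the flux in \eqref{en} is at most $C_0e$. Let $s_2$ be a time in $I(p,r)$. Let $s_1\in J$, or $s_1=s(t_0)$ if $J$ is not available. Take a nonincreasing $\chi_0$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Test \eqref{en} on $[s_1,s_2]$ with $\chi_0\big((|y-x|+C_0(s-s_2))/r\big)$. The terms with derivatives of the cutoff have a favorable sign, and the cutoff is supported in $\bar B_{\Lambda r}$ with $\Lambda=2+3C_0$.

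Estimate \eqref{c2} at radius $\Lambda r$ bounds the right side of \eqref{en}. It also bounds the second term of $A(p,r)^2$. We conclude by averaging over $s_1\in J$. If $J$ is not available, (H1) shows that the initial term contributes $O(\e^2r^2)$, which is admissible.
\end{proof}

We now use the wave equation to bound $\pa g$ on $J$. By \eqref{evo} and \eqref{ric},
\[
\pa_sk_{ij}+\tfrac12\pa_a(\nu g^{ab}\pa_bg_{ij})=\pa_{(i}(\nu V_{j)})-\pa_i\pa_j\nu+O(e+|\pa\nu|^2).
\]
Let $\psi_{ij}$ be symmetric on $J\times B_R$ and vanish on $\pa B_R$. Testing with $\zeta\psi$ gives
\begin{multline}\label{weak}
\Big|\Big\langle\int_{B_R}\nu g^{ab}\pa_ag_{ij}\pa_b\psi_{ij}\Big\rangle\Big|\les\int_J\int_{B_R}|k|\big(r^{-2}|\psi|+r^{-1}|\pa_s\psi|\big)\\
+\sup_J\int_{B_R}\Big((|V|+|\pa\nu|)\,|\pa_i\psi_{ij}|+(e+|\pa\nu|^2)\,|\psi|\Big).
\end{multline}

\begin{lem}\label{rough}
For small $r$ and $p\in I\times B_3$ we have $A(p,r)\les\e^{1/4}$. For $p\in I\times\{0\}$ this holds for all $r\le2$.
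\end{lem}

\begin{proof}
By Lemma \ref{prop} we may assume that $J$ is available. Let $R=2\Lambda r$ and $\psi=\chi(g-\delta)$, with $\chi$ a cutoff in $B_R$ equal to $1$ on $B_{\Lambda r}$. Then $|\psi|\les\e$ and $|\pa_s\psi|\les|k|$. By \eqref{divg} and \eqref{v}, $\|\pa_i\psi_{ij}\|_{L^2}\les\e r^{1/2}$.

By \eqref{n1} and \eqref{c1}, the right side of \eqref{weak} is thus $O(\e r)$. The left side is at least $C^{-1}\langle\int\chi|\pa g|^2\rangle-C\e r$. Moreover $\langle\int_{B_R}|k|^2\rangle\les\e r$ by \eqref{c1}. Lemma \ref{prop} gives the first assertion.

For the second, use \eqref{harnack} to cover $I(p,2)\times B_2$ by a bounded number of cylinders of fixed small radius.
\end{proof}

This bound is not summable over the scales. The next lemma supplies the summability. Put $r_0=\eta^{2/\kappa}\le\eta^2$.

\begin{lem}\label{decay}
Let $0<\theta\le1/(2\Lambda)$, $R\le r_0$ and $r=\theta R$. Let $\bar\omega(R)$ be the oscillation of $\phi$ on $J\times B_{8R}$ if $J$ is available, and $0$ otherwise. Then
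\[
A(p,\theta R)\le C\theta A(p,R)+C_\theta\,\alpha^{1/2}(\bar\omega+v+\beta)^{1/2},
\]
where $\alpha,\beta,\bar\omega,v$ are evaluated at radius $R$, and $C$ does not depend on $\theta$.
\end{lem}

\begin{proof}
Again we may assume that $J$ is available. Write $A=A(p,R)$ and $Z=R\alpha(\bar\omega+v+\beta)$. Let $\hat g=\langle g\rangle$. Let $h_{ij}$ be the Euclidean harmonic function on $B_R$ with the boundary values of $\hat g_{ij}$. With $\chi$ a cutoff in $B_R$ equal to $1$ on $B_{R/2}$, we use the test functions
\[
\psi_1=\hat g-h,\qquad\psi_2=\chi(g-\hat g).
\]
The maximum principle and the Dirichlet principle give
\[
|\psi_1|\les\e,\qquad\|\pa\psi_1\|_{L^2}+\|\pa h\|_{L^2}\les R^{1/2}A,\qquad\|\psi_1\|_{L^1}\les R^3A .
\]
On $J$ we have $|g-\hat g|\les\int_J|k|ds$. Therefore
\[
|\psi_2|\les\bar\omega\le\e,\qquad\|\pa\psi_2\|_{L^2}\les R^{1/2}A,\qquad|\pa_s\psi_2|\les|k| .
\]

We estimate the right side of \eqref{weak}. Since $\psi_1$ does not depend on $s$, \eqref{c1} at radius $R$ gives
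\[
\int_J\int_{B_R}|k|(|\psi_1|+|\psi_2|)\les\bar\omega R^3A,\qquad\int_J\int_{B_R}|k|^2\les\bar\omega R^2\alpha .
\]
By \eqref{n1}, the second line of \eqref{weak} is at most $CR\big((v+\beta)A+\e\alpha^2\big)$. By \eqref{harnack}, $|\nu g^{ab}-\delta^{ab}|\les\eta^2$ on $B_R$. So replacing $\nu g^{ab}$ by $\delta^{ab}$ on the left of \eqref{weak} costs $O(\eta^2RA^2)$. Since $A\les\alpha$ and $\eta\alpha\le\beta$, we obtain
\[
\Big|\Big\langle\int_{B_R}\pa g\cdot\pa\psi_l\Big\rangle\Big|\le C_\theta Z,\qquad l=1,2 .
\]
For $l=1$ the expression on the left is $\int|\pa(\hat g-h)|^2$. For $l=2$ it is $\langle\int\chi|\pa(g-\hat g)|^2\rangle+O(R\bar\omega A)$. Hence
\[
\Big\langle\int_{B_{R/2}}\big(|\pa(g-h)|^2+|k|^2\big)\Big\rangle\le C_\theta Z .
\]
Finally $|\pa h|\les A/R$ on $B_{R/2}$, because $h$ is harmonic. So $r^{-1}\int_{B_{\Lambda r}}|\pa h|^2\les\theta^2A^2$. Inserting these two bounds in Lemma \ref{prop} gives the result.
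\end{proof}

\begin{proof}[End of the proof of Proposition \ref{boot}]
Fix a universal $\theta$ with $C\theta\le1/2$ in Lemma \ref{decay}. Then fix $L\ge16/\theta$, large enough for Lemma \ref{cubic}. Let $p\in I\times\{0\}$. Let $\varphi(s)$ be the value of $\phi$ on its normal line, extended by $0$ before $t_0$.

Since $n\le1$, an $s$-interval of length $r/2$ lasts at least $r/2$ in $t$. In that time a curve of speed $L$ can travel the distance $8R=8r/\theta$. Therefore
\[
\bar\omega(R)\le\varphi(-\theta R/2)-\varphi(-3\theta R).
\]
As $\varphi$ is nondecreasing with values in $[0,\e]$, this gives
\[
\int_0^{r_0}\bar\omega(R)\frac{dR}R\le\e\log6 .
\]
By \eqref{sums} and \eqref{v},
\[
\int_0^{r_0}\alpha\,\frac{dR}R\les\eta,\qquad\int_0^{r_0}(\bar\omega+v+\beta)\frac{dR}R\les\eta^2 .
\]
We integrate Lemma \ref{decay} against $dR/R$ and apply the Cauchy--Schwarz inequality:
\[
\int_0^{\theta r_0}A(p,r)\frac{dr}r\le\frac12\int_0^{r_0}A(p,r)\frac{dr}r+C\eta^{3/2}.
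\]
We absorb the integral over $(0,\theta r_0)$, and use Lemma \ref{rough} on $[\theta r_0,2]$. Since $\e=\eta^8$,
\[
\int_0^2A(p,r)\frac{dr}r\les\eta^{3/2}+\eta^2\log(1/\eta)\les\eta^{3/2}.
\]
This is \eqref{improve}. Proposition \ref{boot} and Theorem \ref{cyl} are proved.
\end{proof}

\end{document}
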